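\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Sums of six cubes via binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sufficiently large integer is a sum of at most six positive cubes, improving Linnik's 1943 bound $G(3)\le 7$.
The proof combines a five-cube identity with genus theory, sieve methods, and OpenAI's recent zero-free half-plane for Hecke $L$-functions over $\QQ(\sqrt{-3})$.
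\end{abstract}

\maketitle

\section{Introduction}

Let $r_s(n):=\#\{\mathbf{x}\in\ZZ_{\ge1}^s: x_1^3+\dots+x_s^3=n\}$, and let $G(3)$ be the least $s$ such that every large integer is a sum of at most $s$ positive cubes.
Congruences modulo $9$ give $G(3)\ge4$.
Linnik \cite{Lin} proved $G(3)\le7$ in 1943, and this has remained the best upper bound.

Six cubes lie at the square-root barrier of the circle method.
With $X:=n^{1/3}$, one expects
\[
r_6(n)=\sum_{0<a<n}r_3(a)r_3(n-a)
\]
to have order $X^3$, and the second moment $\sum_{a\le n}r_3(a)^2$ is at least this large.
Wang \cite{Wang} showed that a power-saving Hooley--Manin conjecture for weighted second moments of this kind makes almost all primes $p\not\equiv\pm4\bmod 9$ sums of three integer cubes, and asked what more can be said for nonnegative cubes.
For $r_6(n)$, even the conjectured second moment only bounds the minor arcs by $O(X^3)$, the size of the main term.
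We prove that $r_6(n)>0$ by a route that avoids this moment.

\begin{theorem}\label{T:main}
Let $\eps>0$. If $n$ is sufficiently large and is not a cube, then $r_6(n)\ge n^{1/3-\eps}$.
In particular, $G(3)\le6$.
\end{theorem}

Theorem~\ref{T:main} follows from the next criterion.

\begin{theorem}\label{T:criterion}
Fix $C_0\ge2$ and $\eps>0$. Let $n$ be sufficiently large and not a cube.
Suppose there are at least $\log n$ primes $p\le(\log n)^{C_0}$ such that $p\equiv1\bmod3$ and $n$ is a nonzero cube modulo $p$.
Then $r_6(n)\ge n^{1/3-\eps}$.
\end{theorem}

The following points place these results in context.
\begin{enumerate}
\item Theorem~\ref{T:criterion} uses only classical results.
To verify its hypothesis for every $n$, we use one recent result, from a preprint that is accompanied by a Lean formalization \cite[Theorem~1.1]{OAI}:
\begin{equation}\label{E:QRH}
\text{\emph{no finite-order Hecke $L$-function over $\QQ(\sqrt{-3})$ vanishes in $\Re s>7/8$.}}
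\end{equation}
Any fixed constant less than $1$ could replace $7/8$.

\item Watson \cite{Wat} simplified Linnik's proof, and Siksek \cite{Sik} showed that every integer greater than $454$ is a sum of at most seven positive cubes.
Hooley \cite{Hoo86} obtained the asymptotic formula for seven cubes under hypotheses of Riemann type for Hasse--Weil $L$-functions.

\item For six cubes, Kawada and Wooley \cite{KW} showed that at most $O(N^{3/7})$ integers up to $N$ are not represented.

\item The recent linear bounds for $G(k)$ of Chow and Dietmann \cite{CD} and of Davidson \cite{Dav} do not improve Linnik's bound for $k=3$.
\end{enumerate}

We now describe the proof.
Linnik used one cube to solve a congruence, and turned the other six into a ternary quadratic form by means of $(y+e)^3+(y-e)^3=2y^3+6ye^2$.
We also spend one cube on a congruence, writing
\begin{equation}\label{E:shape}
n=x^3+3d^3+6dN,\qquad x,d\asymp X.
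\end{equation}
The remaining five cubes yield only a binary form, and a fixed binary form misses almost every $N$.
Our main observation is that a rational curve on the surface $2y_1^3+2y_2^3+y_3^3=3$ lets us test the \emph{same} integer $N$ against a whole family of binary forms, indexed by pairs $(u,v)$ of size $(\log n)^{O(1)}$.
The discriminant is $-(3u+v)(u+3v)$ up to a square, so it is a product of two independent linear forms.
This makes the family accessible to the large sieve.

In \S\ref{S:forms} we set up the forms, and remove the class group obstruction by forcing a fixed square $k^2$ to divide $N$.
In \S\ref{S:denominators} we find many points on the curve whose denominators have only small prime factors, so that they can be cleared simultaneously.
In \S\ref{S:family} we construct and study solutions of \eqref{E:shape}.
In \S\ref{S:endgame} we show that, for many of these solutions, some form in the family represents $N$.

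Several ingredients adapt earlier ideas.
The use of a rational curve was suggested by Mahler's identity \cite{Mah}.
Representation by unions of binary forms is studied in \cite{GS}, and covering class groups by products of primes in \cite{BF}; Lemma~\ref{L:k} is the random subset argument of Erd\H{o}s and R\'enyi \cite{ER}.
Proposition~\ref{P:smooth} is a variant of results on friable values of reducible cubic forms \cite{BBDT}, and its proof uses bilinear arguments like those of \cite{FI,FH}.
Lemma~\ref{L:equi} is Hooley's method for roots of congruences \cite{Hoo64} (see also \cite{KS}).
Lemma~\ref{L:divisors} lifts a congruence in a small box to an equation, as in \cite{CGOS}.
Lemma~\ref{L:low} descends from Linnik's work on the least quadratic nonresidue.

\subsection{Conventions}
The letters $p,\ell$ denote primes, and $e(t):=e^{2\pi it}$.
We write $\leg{\cdot}{\cdot}$ for the Jacobi symbol, $\omega(t)$ for the number of prime divisors of $t$, and $\omega'(t)$ for the number of odd ones.
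A \emph{form} is a primitive positive definite integral binary quadratic form.
Implied constants may depend on parameters that have been declared fixed. They need not be effective.

We use the Siegel--Walfisz theorem and the large sieve \cite[Chapters 5 and 7]{IK}. The latter says that for a sequence $(a_t)_{1\le t\le T}$, both
\[
\sum_{q\le R}\ \sideset{}{^*}\sum_{h\bmod q}\Big|\sum_t a_te(ht/q)\Big|^2
\quad\text{and}\quad
\sum_{q\le R}\ \sideset{}{^*}\sum_{\chi\bmod q}\Big|\sum_t a_t\chi(t)\Big|^2
\]
are at most $(R^2+T)\sum|a_t|^2$. The stars restrict to reduced residues and to primitive characters.

We also use the fundamental lemma of the sieve \cite[Lemma~6.3]{IK}, in the following form.
There is an absolute constant $\sigma\ge1$ such that, if $\Pi$ is a product of distinct primes in $[5,z]$, then there are weights $|\lambda_e|\le1$, supported on $e\mid\Pi$ with $e\le z^\sigma$, satisfying
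\begin{equation}\label{E:sieve}
\sum_{e\mid t}\lambda_e\le\one_{\gcd(t,\Pi)=1},\qquad
\sum_e\lambda_eg(e)\ge\frac12\prod_{\ell\mid\Pi}(1-g(\ell))
\end{equation}
for all integers $t$ and all multiplicative $g$ with $0\le g(\ell)\le3/\ell$.

\section{General five-cube setup}\label{S:forms}

\subsection{An identity}
Given integers $u,v$, put
\begin{gather*}
A:=3u+v,\qquad B:=u+3v,\qquad Q:=u^2+3uv+v^2,\qquad W:=(u+v)Q,\\
D_1:=v^2A,\qquad D_2:=u^2B,\qquad D_3:=(u+v)(u^2+5uv+v^2).
\end{gather*}
With $w=u+v$ and $t=uv$, we have
\begin{equation}\label{E:wt}
D_1+D_2=w^3,\qquad AB=3w^2+4t,\qquad Q=w^2+t,\qquad D_3=w(w^2+3t).
\end{equation}
Hence $2D_1^3+2D_2^3=w^3(2w^6-18w^2t^2-24t^3)$, and adding $D_3^3$ gives
\begin{equation}\label{E:identity}
2D_1^3+2D_2^3+D_3^3=3W^3.
\end{equation}
(This parametrizes the section of $2y_1^3+2y_2^3+y_3^3=3$ by its tangent plane at $(1,1,-1)$.)

\begin{definition}
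A pair of coprime positive integers $(u,v)$ is \emph{admissible} if $4/5\le u/v\le5/4$ and $(u,v)\equiv(1,64)\bmod168$.
Its \emph{discriminant} is $\Delta:=-4D_1D_2$.
An integer $k\ge1$ is \emph{complete} for $\Delta$ if every form of discriminant $\Delta$ represents a divisor of $k$.
\end{definition}

For an admissible pair, $8\mid v$ and $u\equiv v\equiv1\bmod21$.
The integers $u,v,A,B$ are pairwise coprime and prime to $21$, and $u,A,B,W$ are odd.

\subsection{Genus theory}

\begin{proposition}\label{P:five}
Let $(u,v)$ be admissible, let $k$ be complete for its discriminant, and let $d$ be a positive multiple of $W$.
Let $M\equiv1\bmod8$ be a positive integer with $k^2M\le d^2/1000$. Suppose that
\begin{enumerate}
\item[(G1)] $\leg M\ell=1$ for every odd prime $\ell\mid uvAB$;
\item[(G2)] $\leg{-AB}p=1$ for every prime $p$ dividing $M$ to an odd power.
\end{enumerate}
Then $3d^3+6dk^2M$ is a sum of five positive cubes.
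\end{proposition}

\begin{proof}
Let $f:=D_1e_1^2+D_2e_2^2$, a form of discriminant $\Delta=-4u^2v^2AB$.
We use standard facts about genera and composition \cite[\S\S2--3]{Cox}.

By \eqref{E:wt}, we have $-AB\equiv4u^2\bmod p$ if $p\mid u+v$, and $-AB\equiv(u+v)^2\bmod p$ if $p\mid Q$.
Since $\gcd(W,2uv)=1$, every prime $p\mid W$ therefore has $\leg\Delta p=1$.
By (G1) and (G2), $WM$ is prime to $\Delta$, and is a square times a product of primes with $\leg\Delta p=1$.
So some form $f'$ of discriminant $\Delta$ represents $WM$.

Next, $f$ represents $WM$ modulo $\Delta$.
Indeed, if an odd prime $\ell$ divides $D_1$, then $v\equiv0$ or $v\equiv-3u\bmod\ell$. In either case $Q\equiv u^2$, so $WD_2\equiv(u+v)^4u^2\bmod\ell$.
By (G1), $WM/D_2$ is then a square in $\ZZ_\ell^\times$.
Odd primes dividing $D_2$ are symmetric.
Finally $WD_2\equiv u^6\equiv1\bmod8$, so $WM/D_2$ is a square in $\ZZ_2^\times$.

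Thus $f$ and $f'$ lie in the same genus, and $[f]=[f']\,\mathfrak c^2$ for some class $\mathfrak c$.
The class $\mathfrak c$ represents a divisor of $k$, so $\mathfrak c^2$ represents $k^2$.
By composition, there are integers $e_1,e_2$ with $D_1e_1^2+D_2e_2^2=Wk^2M$.
Put $g:=d/W$. By \eqref{E:identity},
\[
(gD_1+e_1)^3+(gD_1-e_1)^3+(gD_2+e_2)^3+(gD_2-e_2)^3+(gD_3)^3=3d^3+6dk^2M.
\]
For $i=1,2$ we have $D_i/W\ge\frac4{10}(\frac45)^3>\frac15$.
Hence $gD_i>d/5$, while $e_i^2\le5k^2M\le d^2/200$. So all five cubes are positive.
\end{proof}

\subsection{Class groups}

\begin{lemma}\label{L:k}
Fix $C\ge1$. Let $L$ be large, let $L\le H\le L^C$, and put $T:=\exp(L^{1/10})$.
There is a product $k$ of $O(\log L)$ distinct primes $\ell\equiv2\bmod3$ in $(T,2T]$ that is complete for the discriminant of every admissible pair with $u,v\le H/2$.
\end{lemma}

\begin{proof}
There are at most $H^2$ such discriminants $\Delta$, and each has $|\Delta|\le H^6$ and $3\nmid\Delta$.
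Let $\ell$ be a uniformly random prime in $(T,2T]$ with $\ell\equiv2\bmod3$.
If $\leg\Delta\ell=1$, let $\mathfrak c_\ell$ be a class of discriminant $\Delta$ representing $\ell$. Otherwise let $\mathfrak c_\ell$ be the identity.
We claim that
\begin{equation}\label{E:half}
\EE\,\Re\chi(\mathfrak c_\ell)=\tfrac12+o(1)
\end{equation}
uniformly over $\Delta$ and the nontrivial characters $\chi$ of its class group.

By Siegel--Walfisz, $\leg\Delta\ell=-1$ with probability $\frac12+o(1)$.
View $\chi$ as a Hecke character of $\QQ(\sqrt\Delta)$.
Its twist by $\leg{\mathrm N(\cdot)}3$ is ramified above $3$, so is also nontrivial.
The field discriminant and both conductors are $(\log T)^{O(1)}$.
The classical zero-free region and prime ideal theorem \cite[Theorems~5.35 and~5.13]{IK} then show that both characters sum to $o(T/\log T)$ over prime ideals with norm in $(T,2T]$.
(An exceptional zero can occur only for real $\chi$. In that case the $L$-functions factor into Dirichlet $L$-functions, and Siegel's theorem applies.)
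Subtracting the two sums shows that split primes contribute $o(1)$ to \eqref{E:half}. This proves the claim.

Choose $J:=\lceil100\log H\rceil$ independent random primes $\ell_1,\dots,\ell_J$ as above. They are distinct with probability $1-o(1)$.
By \eqref{E:half}, $\EE\,|\frac12(1+\chi(\mathfrak c_\ell))|^2=\frac34+o(1)$. Hence
\[
\EE\sum_\Delta\sum_{\chi\ne1}\prod_{i\le J}\Big|\frac{1+\chi(\mathfrak c_{\ell_i})}2\Big|\le H^8(0.9)^J=o(1).
\]
Fix distinct primes for which the double sum is less than $1$.
By Fourier inversion, every class of each discriminant is a product of a subset of the $\mathfrak c_{\ell_i}$, and so represents a divisor of $k:=\ell_1\cdots\ell_J$.
\end{proof}

\section{Statistics of denominators}\label{S:denominators}

Proposition~\ref{P:five} requires $W\mid d$. To use many pairs with the same $d$, we need the denominators $W$ to have only small prime factors.
We also arrange for $A$ to have a larger prime factor, over which we will later sum characters.

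\begin{proposition}\label{P:smooth}
Fix an even integer $j\ge60$. Let $H$ be large and $H^{2/j}\le P\le H^{1/30}$.
There are $\gg H^2(\log H)^{-3j-3}$ admissible pairs with $u,v\le H/2$ such that
\begin{enumerate}
\item $W$ is a product of $3j+2$ primes $p\equiv2\bmod3$, each with $H^{1/(j+1)}\ll p\ll H^{2/(2j+1)}$;
\item $A$ has a prime factor in $(P,2P]$.
\end{enumerate}
\end{proposition}

\subsection{Weights}
Let $\theta:=(1+\sqrt5)/2$ and $\mc O:=\ZZ[\theta]$.
Identify $(u,v)\in\ZZ^2$ with $\xi=u\theta+v\theta^{-1}\in\mc O$. Then
\[
\xi\bar\xi=-Q,\qquad \xi+\bar\xi=u-v,\qquad w(\xi):=u+v=(\xi-\bar\xi)/\sqrt5,
\]
and $A=A(\xi)$ is a linear form on $\mc O$ independent of $w$.
Put
\[
Z:=H^{1/(2j+1)},\quad Z_0:=H^{1/(j+1)},\quad \rho:=(\log H)^{6j+6},\quad R:=\rho^3,\quad \mc I:=[Z,(1+\tfrac1{100j})Z].
\]

We use Mitsui's theorem \cite{Mit} (see also \cite{Kai}).
For either sign, the prime elements $\pi\in\mc O$ with $\pi,\pm\bar\pi\in\mc I$ number $\asymp Z^2/\log Z$.
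They are equidistributed among the classes of $(\mc O/q\mc O)^\times$, with error $O(Z^2e^{-c\sqrt{\log Z}})$, uniformly for integers $q\le(\log Z)^{O(1)}$.

Let $\xi^*:=\theta+64\theta^{-1}$ and $\pi^*:=\xi^*\theta^{-1}$. The norm of $\pi^*$ is $4289$, which is prime to $168$ and is $2\bmod3$.
Let $\beta(\xi_2)$ count the factorizations $\xi_2=\pi_1\cdots\pi_{2j}$ into primes $\pi_i\equiv\pi^*\bmod168$ with $\pi_i,\bar\pi_i\in\mc I$.
Let $\mc A$ be the set of primes $\xi_1\equiv\xi^*(\pi^*)^{-2j}\bmod168$ with $\xi_1,-\bar\xi_1\in\mc I$.
All these primes have absolute norm $2\bmod3$, so their absolute norms are rational primes.
For $F\colon\mc O\to\mathbb R$, put
\[
\Sigma[F]:=\sum_{\xi_1\in\mc A}\sum_{\xi_2}\beta(\xi_2)F(\xi_1\xi_2).
\]
Then $\Sigma[1]\asymp H^2(\log H)^{-2j-1}$, and each $\xi=\xi_1\xi_2$ occurs $O(1)$ times.
Every such $\xi$ has $\xi,-\bar\xi\in[H,1.03H]$. Thus $u,v\in[0.4H,0.5H]$, and $(u,v)\equiv(1,64)\bmod168$.

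Let $\mc R$ be the multiset of products of ordered $j$-tuples of primes $p\equiv2\bmod3$ in $(Z_0,2Z_0]$.
Let $\vartheta(t):=\log t$ if $t$ is a prime, and $\vartheta(t):=0$ otherwise.
Writing $c_q$ for the Ramanujan sum, define functions supported on $1\le w\le H$ by
\[
\gamma(w):=\frac1{|\mc R|}\sum_{r\in\mc R}r\,\vartheta(w/r),\qquad
\gamma^\sharp(w):=\sum_{q\le R}\frac{\mu(q)}{\phi(q)}c_q(w),\qquad
\gamma^\flat:=\gamma-\gamma^\sharp.
\]
Then $0\le\gamma\ll(\log H)^{j+1}$ and $\|\gamma^\sharp\|_2^2\ll H\log R$, so $\|\gamma^\flat\|_2^2\ll H(\log H)^{2j+2}$.
Apply Siegel--Walfisz for each $r$, and sum geometric series for $\gamma^\sharp$. The two main terms are both $t\mu(q)/\phi(q)$ for $t\le H$, and we get
\begin{equation}\label{E:SW}
\widehat\gamma_t(h/q):=\sum_{w\le t}\gamma^\flat(w)e(hw/q)\ll He^{-c\sqrt{\log H}}
\qquad(q\le R,\ \gcd(h,q)=1).
\end{equation}

Finally, put
\[
\kappa(A):=\sum_{P<p\le2P}\one_{p\mid A},\qquad
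\kappa^\flat(A):=\sum_{P<p\le2P}\Big(\one_{p\mid A}-\frac1p\Big).
\]
Both are $O(1)$ for $0<A\ll H$.

\subsection{Bilinear work}
Since $\beta\ll1$, Cauchy's inequality gives, for any weight $\Psi\ge0$ that is at least $1$ on the support of $\beta$,
\begin{equation}\label{E:Cauchy}
\Sigma[F]^2\ll\frac{H^2}{Z^2}\sum_{\xi_1,\xi_1'\in\mc A}\Big|\sum_{\xi_2}\Psi(\xi_2)F(\xi_1\xi_2)F(\xi_1'\xi_2)\Big|.
\end{equation}
Each $\xi_1\in\mc A$ is a primitive lattice vector.
So $\xi_2\mapsto w(\xi_1\xi_2)$ is a primitive linear form, with coefficient vector of length $\asymp Z$.

\begin{lemma}\label{L:gamma}
We have $\Sigma[\gamma(w)]\asymp H^2(\log H)^{-2j-1}$.
\end{lemma}

\begin{proof}
First consider $\gamma^\sharp$.
Fix $\xi_2$ and a square-free $q\le R$. By Mitsui's theorem, $\xi_1\xi_2$ is equidistributed among the reduced classes modulo $168q$ that are congruent to $\xi^*$ modulo $168$.
For $\ell\mid42$ we have $c_\ell(w)=-1$, since $w\equiv65\bmod168$.
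For $\ell\nmid42$, put $\chi(\ell):=\leg5\ell$. Exactly $\ell-1$ of the $(\ell-1)(\ell-\chi(\ell))$ units modulo $\ell$ have $\ell\mid w$, so $c_\ell(w)$ has mean $\chi(\ell)/(\ell-\chi(\ell))$.
Therefore
\[
\frac{\Sigma[\gamma^\sharp(w)]}{\Sigma[1]}
=\prod_{\ell\mid42}\frac\ell{\ell-1}\prod_{\ell\nmid42}\Big(1-\frac{\chi(\ell)}{(\ell-1)(\ell-\chi(\ell))}\Big)+o(1)\asymp1.
\]

For $\gamma^\flat$, use \eqref{E:Cauchy} with $\Psi$ a fixed smooth compactly supported function dilated by $H/Z$.
Write $w=w(\xi_1\xi_2)$ and $w'=w(\xi_1'\xi_2)$, and let $g\ll Z^2$ be the determinant of these two linear forms in $\xi_2$.
Given $\xi_1$ and $g$, there are $O(1)$ choices of $\xi_1'$.

There are thus $O(Z^4/\rho)$ pairs with $|g|\le Z^2/\rho$.
Each value of $w$ or $w'$ is taken $O(H/Z^2)$ times on the support of $\Psi$. So for each such pair, the inner sum in \eqref{E:Cauchy} is $\ll(H/Z^2)\|\gamma^\flat\|_2^2$.

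Suppose $|g|>Z^2/\rho$.
As both linear forms are primitive, $\xi_2\mapsto(w,w')$ maps $\mc O$ bijectively onto a lattice $w'\equiv aw\bmod g$ with $\gcd(a,g)=1$.
As a function of $(w,w')$, the weight $\Psi$ has derivatives of order $i$ of size $O_i((\rho/H)^i)$.
Insert smooth cutoffs in $w$ and $w'$ that equal $1$ on $[0,H]$ and vanish beyond $2H$, sum by parts in both variables, and apply Cauchy over residue classes modulo $g$.
This bounds the inner sum by
\[
\ll\frac{\rho^2}H\int_0^{2H}\mc V(t;g)\,dt,\qquad
\mc V(t;g):=\sum_{b\bmod g}\Big|\sum_{\substack{w\le t\\w\equiv b\bmod g}}\gamma^\flat(w)\Big|^2
=\frac1{|g|}\sum_{h\bmod g}|\widehat\gamma_t(h/g)|^2.
\]
Reduce $h/g$ to lowest terms. By \eqref{E:SW} for $q\le R$, and the large sieve on dyadic ranges for $q>R$,
\[
\sum_{0<|g|\ll Z^2}\mc V(t;g)\ll\log H\sum_{q\ll Z^2}\frac1q\ \sideset{}{^*}\sum_{h\bmod q}|\widehat\gamma_t(h/q)|^2\ll\frac{H^2(\log H)^{2j+3}}R.
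\]
Each $g$ arises from $O(Z^2)$ pairs. Altogether,
\[
\Sigma[\gamma^\flat(w)]^2\ll H^4(\log H)^{2j+3}(\rho^{-1}+\rho^2R^{-1})\ll H^4(\log H)^{-4j-3},
\]
which is $o(\Sigma[1]^2)$.
\end{proof}

\begin{lemma}\label{L:kappa}
We have $\Sigma[\gamma(w)\kappa^\flat(A)]\ll H^2Z^{-1/6}$.
\end{lemma}

\begin{proof}
Use \eqref{E:Cauchy} with $\Psi$ the indicator function of the box $\xi_2,\bar\xi_2\in[H/Z,1.03H/Z]$.
The summand is $\kappa^\flat(\Lambda(\xi_2))$ times three functions of $\Lambda_1(\xi_2),\Lambda_2(\xi_2),\Lambda_3(\xi_2)$, where
\[
(\Lambda,\Lambda_1,\Lambda_2,\Lambda_3)(\xi_2):=\big(A(\xi_1\xi_2),\,w(\xi_1\xi_2),\,w(\xi_1'\xi_2),\,A(\xi_1'\xi_2)\big).
\]
The form $\Lambda$ is never proportional to $\Lambda_1$. Given $\xi_1$, it is proportional to $\Lambda_2$ or $\Lambda_3$ for only $O(1)$ values of $\xi_1'$. We bound these $O(Z^2)$ pairs trivially.

For any other pair, choose nonzero $\eta_i\in\mc O$ of size $O(Z)$ with $\Lambda_i(\eta_i)=0$.
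Then $a_i:=\Lambda(\eta_i)$ is nonzero and $O(Z^2)$, so $0<|a_i|<P$.
Shift $\xi_2$ by $h_1\eta_1+h_2\eta_2+h_3\eta_3$, and average over $1\le h_i\le P^{20}$. Only a proportion $O(P^{20}Z^2/H)=O(P^{-1})$ of the box is affected by the boundary.

For fixed $\xi_2$, the function of $\Lambda_i$ does not depend on $h_i$.
Three applications of Cauchy therefore bound the average over $\mathbf h$ by $O((\log H)^{2j+2}\,\Xi^{1/8})$, where
\[
\Xi:=\EE_{1\le h_i^0,h_i^1\le P^{20}}\prod_{\nu\in\{0,1\}^3}\kappa^\flat\big(\Lambda(\xi_2)+a_1h_1^{\nu_1}+a_2h_2^{\nu_2}+a_3h_3^{\nu_3}\big).
\]
Expand $\Xi$ as a sum over $8$-tuples of primes, and replace each average by a complete average modulo the product of those primes. The total error is $O(P^{-4})$.
A prime that occurs just once gives the factor $0$.
A prime $p$ that occurs at least twice gives a factor $O(p^{-2})$, because any two of the eight linear forms in the $h$'s are independent modulo $p$.
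Hence $\Xi\ll P^{-1}$, and
\[
\Sigma[\gamma(w)\kappa^\flat(A)]^2\ll H^4(\log H)^{2j+2}(Z^{-2}+P^{-1/8}).
\]
This suffices, since $P\ge Z^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:smooth}]
Since $\kappa-\kappa^\flat$ is a constant of size $\asymp1/\log H$, the two lemmas give $\Sigma[\gamma(w)\kappa(A)]\gg H^2(\log H)^{-2j-2}$.
So $\gg H^2(\log H)^{-3j-3}$ distinct pairs $(u,v)$ occur with positive weight.

For each of them, $Q$ is a product of $2j+1$ primes $p\equiv2\bmod3$ of size $\asymp Z^2$.
Also $u+v=rp$ with $r\in\mc R$ and $p\asymp Z_0$. Here $p\equiv2\bmod3$, since $u+v\equiv2$ and $r\equiv2^j\equiv1\bmod3$.
A common prime factor of $u$ and $v$ divides $u+v$, so is $\gg Z_0$. Only $O(H^2/Z_0)$ pairs have such a factor, and we discard them.
\end{proof}

\section{Distribution of the sixth cube}\label{S:family}

\subsection{Parameters}
Fix $C_0\ge2$ and $\eps\in(0,1/100)$, and let $n$ satisfy the hypotheses of Theorem~\ref{T:criterion}.
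Put $X:=n^{1/3}$ and $L:=\log n$.
Let $m$ be a product of $s:=\lfloor\eps L/(C_0\log L)\rfloor$ distinct primes supplied by the hypothesis, so that $m\le n^\eps$.
With $\sigma$ as in \eqref{E:sieve}, put
\[
K:=3^s,\qquad z:=K^{1/(40\sigma)}.
\]
Then $\log z\asymp L/\log L$. So there is $C_1=C_1(C_0,\eps)\ge1$ such that
\begin{equation}\label{E:omega}
2^{\omega(M)}\le L^{C_1}\qquad\text{whenever $1\le M\le n$ has no prime factor $\le z$.}
\end{equation}
Now put
\[
Y:=L^{192(C_1+16)},\qquad P:=Y^{2000},\qquad H:=L^{j+2},
\]
where $j\ge60$ is a fixed even integer, large enough that $P\le H^{1/30}$. Note that $P\ge H^{2/j}$.
Let $k$ be given by Lemma~\ref{L:k}. Each of $k,Y,P,H$ is $z^{o(1)}$.

\begin{lemma}\label{L:V}
There is a set $\mc S$ of at least $H^2L^{-10}$ admissible pairs with $u,v\le H/2$, and an integer $V=n^{o(1)}$, with the following properties.
For every pair in $\mc S$, we have $W\mid V$, and $A$ has a prime factor in $(P,2P]$.
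Every prime $p\mid V$ satisfies $p\equiv2\bmod3$, $p\nmid2n$, and $p\le L^2$.
\end{lemma}

\begin{proof}
For the pairs in Proposition~\ref{P:smooth}, the primes $p\mid W$ satisfy $L^{1+1/(j+1)}\ll p\le L^{1+2/j}$.
Each such prime divides $W$ for $O(H^2/p)$ pairs, and $\omega(n)\ll L$.
We may therefore discard the $O(H^2L^{-1/(j+1)})$ pairs with $\gcd(W,n)>1$.

Partition the primes dividing the remaining denominators into $O(L^{3/j})$ groups, each with at most $L^{1-1/j}$ members.
There are $O(L^{9+6/j})$ ways to choose $3j+2$ groups.
So some choice contains all the prime factors of $W$ for at least $H^2L^{-10}$ pairs.
Let $V$ be the $(3j+2)$th power of the product of the primes in these groups. Then $\log V\ll L^{1-1/j}\log L$.
\end{proof}

\subsection{The family}
Choose $x^*,d^*$ modulo $48$, with $\gcd(d^*,6)=1$, so that $(x,d)\equiv(x^*,d^*)\bmod48$ implies
\begin{equation}\label{E:23}
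n-x^3-3d^3\equiv6d\bmod16,\qquad n-x^3-3d^3\equiv\pm3\bmod9.
\end{equation}
For the first congruence, make $n-x^3$ odd and note that $d\mapsto3d^3+6d$ permutes the odd classes modulo $16$.
For the second, take $x\equiv n\bmod3$. At least one of $d\equiv\pm1\bmod3$ then works.

Let $T_i:=n^{2^{-i-3}}$ for $i\ge1$.
Two consecutive indices $I$ satisfy $z^{1/40}<T_I\le z^{1/10}$. Choose the one with $2^{I+1}Vm\equiv d^*\bmod3$. Then $I\ll\log L$.
Put $T_0:=X/(2VmT_1\cdots T_I)$, so that $T_0\ge n^{1/6}$.
For $0\le i\le I$, let $\mc B_i$ be the set of primes $b\equiv2\bmod3$ with $b\nmid n$ in $(T_i,(1+\frac1{10I})T_i]$.
These sets are disjoint, and $|\mc B_i|\gg T_i/L^2$. Define
\[
\mc D^*:=\{Vmb_0\cdots b_I:b_i\in\mc B_i\},\qquad
\mc D:=\{d\in\mc D^*:d\equiv d^*\bmod48,\ \gcd(n-3d^3,k)=1\}.
\]
Every $d\in\mc D^*$ lies in $(X/2,2X/3]$ and is prime to $6kn$. The congruence $x^3\equiv n\bmod d$ has exactly $K$ solutions.

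Given $b_1,\dots,b_I$, the condition modulo $48$ keeps a positive proportion of $b_0\in\mc B_0$.
Each prime $\ell\mid k$ excludes at most one class of $b_0$ modulo $\ell$, and $\ell>\exp(L^{1/10})$, so these exclusions are negligible. Hence
\begin{equation}\label{E:Dsize}
|\mc D|\gg|\mc D^*|\ge n^{1/3-\eps-o(1)}.
\end{equation}

Let $\mc F$ be the set of pairs $(d,x)\in\mc D\times\ZZ$ with $x\equiv x^*\bmod48$ and $x^3\equiv n-3d^3\bmod dk^2$.
For each $d$, the latter congruence has $K$ solutions. On $\mc F$, put
\begin{equation}\label{E:M}
M=M(d,x):=\frac{n-x^3-3d^3}{6dk^2}.
\end{equation}
By \eqref{E:23}, $M$ is an integer with $M\equiv1\bmod8$ and $3\nmid M$.

Fix a smooth $\Phi\ge0$ supported in $(0,10^{-4})$ with $\int\Phi=1$, and let $x_d:=(n-3d^3)^{1/3}$.
From now on we write
\[
\EE[F]:=\frac{48k^2}{K|\mc D|X}\sum_{(d,x)\in\mc F}d\,\Phi\Big(\frac{x_d-x}X\Big)F(d,x),\qquad \PP(E):=\EE[\one_E].
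\]
Each pair has weight $O(k^2/(K|\mc D|))$.
If the weight is nonzero, then $0<x<x_d<X$ and $6dk^2M=x_d^3-x^3<3\cdot10^{-4}n$. Since $n<8d^3$, we get
\begin{equation}\label{E:size}
0<k^2M<d^2/1000.
\end{equation}

\subsection{Small moduli}
For $d\in\mc D$ and a prime $\ell\ge5$, define a probability measure $\nu_{d,\ell}$ on $\ZZ/\ell\ZZ$ as follows.
If $\ell\mid dk$, it is uniform.
Otherwise it is the law of the right side of \eqref{E:M} for $x$ uniform modulo $\ell$; this is again uniform if $\ell\equiv2\bmod3$.
Using Hasse's bound, we have
\begin{equation}\label{E:local}
\nu_{d,\ell}(\{0\})\le\frac3\ell,\qquad
\Big|\int\leg\cdot\ell d\nu_{d,\ell}\Big|\le\frac2{\sqrt\ell},\qquad
\nu_{d,\ell}\Big\{\leg\cdot\ell=1\Big\}\ge\frac1{10}\ \text{ if }\ell\ne7.
\end{equation}
The third bound follows from the first two for $\ell\ge13$, and from uniformity for $\ell=5,11$.
For square-free $q$ prime to $6$, let $\nu_{d,q}:=\prod_{\ell\mid q}\nu_{d,\ell}$.

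\begin{lemma}\label{L:equi}
Let $q\le K^{1/20}$ be square-free and prime to $6$, and let $F\colon\ZZ/q\ZZ\to[-1,1]$. Then
\[
\EE[F(M)]=\frac1{|\mc D|}\sum_{d\in\mc D}\int F\,d\nu_{d,q}+O(K^{-1/3}).
\]
In particular, $\EE[1]=1+o(1)$.
\end{lemma}

\begin{proof}
Put $q':=48k^2q$.
For fixed $d$, the function $x\mapsto\one_{(d,x)\in\mc F}F(M)$ has period $dq'$, and $\mc F$ contains $Kq$ classes of $x$ modulo $dq'$.
Over these classes $M\bmod q$ has law $\nu_{d,q}$. This follows from the Chinese remainder theorem, and from Hensel's lemma at primes $\ell\mid dk$ (which do not divide $3x$).

Apply Poisson summation in $x$. The zero frequency gives the main term.
For $p\mid m$, let $S_p(t):=\sum_{y^3\equiv n\bmod p}e(ty/p)$, a sum of three terms.
If $p\nmid q$, then $p$ exactly divides $dq'$, and the Fourier coefficient at $h$ has the factor $S_p(h\,\overline{dq'/p})$, where the bar denotes inversion modulo $p$.
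Bounding the other factors trivially, and using $d\asymp X$, we find that the nonzero frequencies contribute
\begin{equation}\label{E:Poisson}
\ll\sum_{h\ne0}\min\Big(1,\frac{q'^2}{h^2}\Big)\frac1{|\mc D|}\sum_{d\in\mc D^*}\ \prod_{p\mid m,\ p\nmid qh}\frac{|S_p(h\,\overline{dq'/p})|}3.
\end{equation}

Fix $b_1,\dots,b_I$, and extend the sum over $b_0$ to all integers up to $2T_0$ that are prime to $m$. Since $T_0\ge m$, this costs a factor $O(L^2)$ compared with a complete average over $(\ZZ/m\ZZ)^\times$.
In that average the arguments of the $S_p$ are independent uniform units.
The mean of $|S_p|^2$ over units is $(3p-9)/(p-1)<3$.
So the average of the product is at most
\[
3^{-(s-\omega(\gcd(m,qh)))/2}\le K^{-1/2}(q|h|)^{1/2}.
\]
Thus \eqref{E:Poisson} is $\ll L^2q'^2K^{-1/2}\ll K^{-1/3}$.
\end{proof}

\subsection{Large moduli}
For large moduli we need only a small power saving.

\begin{lemma}\label{L:divisors}
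If $r$ is square-free and $z<r\le n$, then $\PP(r\mid M)\ll k^2r^{-1/60}$.
\end{lemma}

\begin{proof}
Choose $1\le i\le I$ such that $T:=T_i$ satisfies $r^{1/20}<T\le r^{1/10}$.
Write $d=d'b$ with $b\in\mc B_i$, and $x=x_0+d't$ with $0\le x_0<d'$ and $0\le t\ll T$.
Since $x_0^3\equiv n\bmod d'$, there are $K|\mc D^*|/|\mc B_i|$ choices of $(d',x_0)$.
We will show that each gives $O(T^{1/2})$ pairs $(t,b)$ with $(d,x)\in\mc F$ and $r\mid M$. Call these pairs \emph{solutions}.
It will follow that $\PP(r\mid M)\ll k^2L^2T^{-1/2}\ll k^2r^{-1/60}$.

We have
\[
6bk^2M=\frac{n-x_0^3}{d'}-3x_0^2t-3x_0d't^2-d'^2t^3-3d'^2b^3.
\]
The coefficient vector on the right is nonzero modulo every prime $\ell$: use the coefficient of $t^3$ if $\ell\nmid d'$, and that of $t$ if $\ell\mid d'$.
So for any five solutions, the determinant with rows $(1,t,t^2,t^3,b^3)$ is divisible by $r$.
It is $O(T^9)$ and $r\ge T^{10}$, so it vanishes.
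Therefore all solutions lie on a curve $ab^3=g(t)$, with $\deg g\le3$ and $(a,g)\ne(0,0)$.

Such a curve is either an absolutely irreducible cubic or a union of at most three lines.
By Bombieri and Pila \cite{BP}, an absolutely irreducible cubic has $O(T^{1/3+o(1)})$ integer points in a square of side $O(T)$, uniformly in its coefficients.

Now consider a line containing at least two solutions. It has an equation $e_1t+e_2b+e_3=0$, with integers $e_i\ll T^2$ and $(e_1,e_2)\ne(0,0)$.
Recall that $b\mid n-x^3$.
If $e_1=0$, then $b$ is fixed and $t$ is determined modulo $b$, so the line has $O(1)$ solutions.
If $e_1\ne0$, then $b$ determines $t$, and
\[
b\mid e_1^3n-(e_1x_0-d'e_3)^3.
\]
The right side is $n^{O(1)}$, and is nonzero because $n$ is not a cube. So there are $O(L)$ choices of the prime $b$.
\end{proof}

\section{Applying the large sieve}\label{S:endgame}

Call $M$ \emph{rough} if it has no prime factor $\le z$.
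Let $f_M(t):=1$ if $\leg M\ell=1$ for all odd primes $\ell\mid t$, and $f_M(t):=0$ otherwise. This function is completely multiplicative.
The pairs satisfying (G1) form the set
\[
\mc S(M):=\{(u,v)\in\mc S:f_M(uvAB)=1\}.
\]
We first show that this set is often large. We then show that it usually contains a pair satisfying (G2).

\begin{lemma}\label{L:main}
We have $\PP\big(M\text{ is rough and }|\mc S(M)|\ge H^2L^{-15}\big)\gg L^{-14}$.
\end{lemma}

\begin{proof}
Fix $(u,v)\in\mc S$, and let $q_0$ be the product of the odd primes dividing $uvAB$. Then $\gcd(q_0,42)=1$ and $q_0\le H^4$.
Apply \eqref{E:sieve} to the primes in $[5,z]$ not dividing $q_0$, and use Lemma~\ref{L:equi} with the moduli $q_0e$ for $e\le K^{1/40}$.
As $M$ is always prime to $6$, \eqref{E:local} gives
\[
\PP\big(M\text{ is rough and }(u,v)\in\mc S(M)\big)
\ge\frac{10^{-\omega(q_0)}}2\prod_{5\le\ell\le z}\Big(1-\frac3\ell\Big)-O(K^{1/40-1/3})\gg L^{-4}.
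\]
Here we used $10^{\omega(q_0)}=H^{o(1)}=L^{o(1)}$.
Summing over $\mc S$ gives $\EE[\one_{M\text{ rough}}|\mc S(M)|]\gg H^2L^{-14}$.
The lemma follows, since $|\mc S(M)|\le H^2$ and $\EE[1]\ll1$.
\end{proof}

For rough $M$ and $(u,v)\in\mc S$, we have
\begin{equation}\label{E:expand}
f_M(uv)=2^{-\omega'(uv)}\sum_{e\mid uv}\leg Me,
\end{equation}
where, here and below, $e$ runs over odd square-free integers.
We treat the ranges $e>Y$ and $e\le Y$ separately.

\subsection{Large divisors of $uv$}
The map $(u,v)\mapsto(A,B)$ is injective, with $8u=3A-B$ and $8v=3B-A$.
For $1\le A,B\le2H$ and any $M$, put
\[
\Theta_M(A,B):=2^{-\omega'(uv)}\sum_{e\mid uv,\ e>Y}\leg Me
\]
if $(A,B)$ comes from a pair $(u,v)\in\mc S$, and $\Theta_M(A,B):=0$ otherwise.

\begin{lemma}\label{L:high}
Outside an event of $\PP$-measure $O(Y^{-1/48})$, we have
\begin{equation}\label{E:cut}
\sum_{A,B}\Theta_M(A,B)F(A)F(B)\ll H^2Y^{-1/192}
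\qquad\text{uniformly for all $F\colon\ZZ\to[-1,1]$.}
\end{equation}
\end{lemma}

\begin{proof}
By two applications of Cauchy, the sum in \eqref{E:cut} is $\ll H\,\Box_M^{1/4}$, where
\[
\Box_M:=\sum_{A,A',B,B'}\Theta_M(A,B)\Theta_M(A,B')\Theta_M(A',B)\Theta_M(A',B')\ge0.
\]
By Markov's inequality, it is enough to prove $\EE[\Box_M]\ll H^4Y^{-1/24}$.

A nonzero summand involves four pairs $(u_i,v_i)\in\mc S$.
The eight integers $8u_i,8v_i$ are given by pairwise non-proportional linear forms in $(A,A',B,B')$.
For $g\le H$, two given ones are both divisible by $g$ for $O(H^4/g^2)$ quadruples.
So only $O(H^4Y^{-1/24})$ quadruples have two of the $u_i,v_i$ with greatest common divisor exceeding $Y^{1/24}$. We bound these using $|\Theta_M|\le1$.

For any other quadruple, $\gcd(u_1v_1,u_2v_2u_3v_3u_4v_4)\le Y^{1/2}$.
Let $e_i\mid u_iv_i$ with $e_i>Y$, and let $q_1$ be the product of the primes dividing $e_1e_2e_3e_4$ to an odd power. Then $q_1>Y^{1/2}$.
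By Lemma~\ref{L:equi} and \eqref{E:local},
\[
\EE\Big[\leg M{e_1e_2e_3e_4}\Big]\ll2^{\omega(q_1)}q_1^{-1/2}+K^{-1/3}\ll Y^{-1/6}.
\]
The factors $2^{-\omega'(u_iv_i)}$ absorb the number of choices of the $e_i$. So these quadruples contribute $O(H^4Y^{-1/6})$.
\end{proof}

\subsection{Small divisors of $uv$}
For each $(u,v)\in\mc S$, fix a prime $p(u,v)\in(P,2P]$ dividing $A$.
Consider triples $\tau=(A_1,B,e)$ of positive integers with $A_1\le2H/P$, $B\le2H$, and $e\le Y$.
Put $c_\tau(p):=2^{-\omega'(uv)}$ if $(pA_1,B)$ comes from a pair $(u,v)\in\mc S$ with $p(u,v)=p$ and $e\mid uv$. Put $c_\tau(p):=0$ otherwise.
These coefficients do not depend on $M$.
Call an odd square-free $r>z$ \emph{exceptional} if
\[
\Big|\sum_{P<p\le2P}c_\tau(p)\leg pr\Big|>\frac P{Y^2}\qquad\text{for some $\tau$.}
\]

\begin{lemma}\label{L:low}
We have $\PP(M\text{ has an exceptional divisor})\ll z^{-1/200}$.
\end{lemma}

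\begin{proof}
Let $z\le R\le2n$ and $t:=\lceil2\log R/\log P\rceil$, so that $R^2\le P^t\le R^2P$ and $2t\le Y^2$.
Fix $\tau$. The $t$th power of $\sum_pc_\tau(p)\leg pr$ is a character sum of length at most $(2P)^t$, and the squares of its coefficients sum to at most $t!\,P^t$.
The characters $\leg\cdot r$ are primitive and distinct.
By the large sieve, the number of $r\le R$ that are exceptional on account of $\tau$ is at most
\[
\frac{(R^2+(2P)^t)\,t!\,P^t}{(P/Y^2)^{2t}}\le2(2tY^4)^t\le2Y^{6t}\le2(R^2P)^{3/1000}\ll R^{1/100}.
\]
There are at most $H^2$ triples $\tau$, and $M<n$.
By Lemma~\ref{L:divisors} and dyadic summation, the probability in question is $\ll k^2H^2z^{1/100-1/60}\ll z^{-1/200}$.
\end{proof}

\subsection{Final calculations}

\begin{proof}[Proof of Theorem~\ref{T:criterion}]
Call a pair $(d,x)\in\mc F$ of nonzero weight \emph{good} if $M$ is rough, $|\mc S(M)|\ge H^2L^{-15}$, the bound \eqref{E:cut} holds, and $M$ has no exceptional divisor.
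By Lemmas~\ref{L:main}, \ref{L:high} and~\ref{L:low}, the good pairs have $\PP$-measure $\gg L^{-14}$.

Fix a good pair. Let $M_1$ be the product of the primes dividing $M$ to an odd power, so that $M_1\equiv1\bmod8$.
The number $\mc N$ of pairs in $\mc S(M)$ satisfying (G2) is given by
\begin{equation}\label{E:detect}
2^{\omega(M_1)}\mc N=\sum_{r\mid M_1}U_r,\qquad U_r:=\sum_{(u,v)\in\mc S(M)}\leg{-AB}r.
\end{equation}
On $\mc S(M)$, quadratic reciprocity gives $\leg{-AB}{M_1}=\leg{M_1}{AB}=1$.
Thus $U_1=U_{M_1}=|\mc S(M)|$.

For any other divisor $r$, write $M_1=rr'$. Both $r$ and $r'$ exceed $z$, and neither is exceptional.
The function $F(t):=f_M(t)\leg tr$ is completely multiplicative, and
\[
|U_r|=\Big|\sum_{(u,v)\in\mc S}f_M(uv)F(A)F(B)\Big|.
\]
Insert \eqref{E:expand}. The terms with $e>Y$ contribute $O(H^2Y^{-1/192})$, by \eqref{E:cut}.
The terms with $e\le Y$ contribute
\begin{equation}\label{E:lowsum}
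\sum_{\tau=(A_1,B,e)}\leg MeF(A_1)F(B)\sum_{P<p\le2P}c_\tau(p)F(p).
\end{equation}
For these primes we have $p\nmid M$, and $\leg Mp=\leg p{M_1}$ by reciprocity. Therefore
\[
F(p)=\frac12\Big(1+\leg p{rr'}\Big)\leg pr=\frac12\leg pr+\frac12\leg p{r'}.
\]
Each inner sum in \eqref{E:lowsum} is thus at most $P/Y^2$ in absolute value, and \eqref{E:lowsum} is $O(H^2/Y)$.
By \eqref{E:omega}, \eqref{E:detect} and the definition of $Y$,
\[
2^{\omega(M_1)}\mc N\ge H^2L^{-15}-O(L^{C_1}H^2Y^{-1/192})=H^2L^{-15}-O(H^2L^{-16})>0.
\]

So some $(u,v)\in\mc S$ satisfies both (G1) and (G2).
For this pair, $W\mid V\mid d$ and $k$ is complete.
By \eqref{E:size} and Proposition~\ref{P:five}, $n-x^3=3d^3+6dk^2M$ is a sum of five positive cubes. Also $x>0$.

Finally, by \eqref{E:Dsize} there are $\gg K|\mc D|k^{-2}L^{-14}\ge n^{1/3-\eps-o(1)}$ good pairs.
Each $x$ occurs in $n^{o(1)}$ of them, since $d\mid n-x^3$.
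Hence $r_6(n)\ge n^{1/3-2\eps}$ for large $n$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose $n$ is not a cube.
The cubic residue symbol $\chi=\leg n\cdot_3$ defines a nontrivial finite-order Hecke character of $\QQ(\sqrt{-3})$, with conductor of norm $n^{O(1)}$.
By \eqref{E:QRH} and the explicit formula,
\[
\sum_{\mathrm N\mathfrak p\le y}\chi(\mathfrak p)\log\mathrm N\mathfrak p\ll y^{7/8}(\log ny)^2.
\]
For $y:=(\log n)^{20}$ this is $o(y)$.
Inert primes and primes dividing $3n$ also contribute $o(y)$.
If $p\equiv1\bmod3$ and $p\nmid n$, then the two primes above $p$ together contribute $2\log p$ when $n$ is a cube modulo $p$, and $-\log p$ otherwise.
So the primes $p\le y$ of the first kind have $\sum\log p\sim y/6$.
Thus Theorem~\ref{T:criterion} applies with $C_0=20$.
A cube is a sum of one positive cube, so $G(3)\le6$.
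\end{proof}

\section{Fewer cubes}

Our argument produces far fewer than the expected $\asymp n$ representations.
It gives no new bound for the second moment of $r_3$, so the conjectures used in \cite{Wang} remain open.

The hypothesis on cubic residues enters only through the factor $K^{-1/2}$ in \eqref{E:Poisson}.
Can the roots of $x^3\equiv n\bmod d$ be equidistributed to a comparable accuracy, for $d\asymp n^{1/3}$, using only primes $p\equiv2\bmod3$?
That would free Theorem~\ref{T:main} from \eqref{E:QRH}.

For five cubes, the same scheme would need a family of binary forms indexed by points on the curve $y_1^3+y_2^3=c$.
This curve has genus one and has too few points of small height for our method.
Deciding whether $G(3)\le5$ seems to require a different idea.

\end{document}
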